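\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz,hyperref}
\usepackage[a4paper,margin=2.8truecm]{geometry}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Om{\Omega}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\pa{\partial}
\def\sm{\setminus}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\W{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\def\avint{\mathop{\rlap{\hskip2.5pt--}\!\int}\nolimits}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\bib}[4]{\bibitem{#1}{\sc#2: }{\it#3. }{#4.}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\title{The honeycomb solves the optimal compliance location problem}
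\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Buttazzo, Santambrogio and Varchon: the compliance of a planar membrane clamped on a large number of equal discs is asymptotically minimal when the discs sit at the centers of a regular hexagonal tiling. The result holds among all configurations, for every size of the discs and for the $p$-Laplacian with any $1<p<+\infty$; for $p>2$ the discs may be points. The same arrangement maximizes the first eigenvalue. In an optimal configuration, all but a vanishing fraction of the Voronoi cells are nearly regular hexagons. On flat tori we obtain a sharp inequality for every number of discs, with equality only for the triangular lattice. The proof does not use a computer.
\end{abstract}

\maketitle

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

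Let $1<p<+\infty$ and let $\Om\subset\R^2$ be a nonempty bounded open set. We write $D_\rho(x)$ for the closed disc of center $x$ and radius $\rho\ge0$, and $D_\rho(X)$ for the union of these discs over $x\in X$. Given a finite set $X$, the $p$-torsion function $w_{X,\rho}$ of the perforated domain is the weak solution of
$$
\begin{cases}
-\Delta_p w=1&\hbox{in }\Om\sm D_\rho(X),\\
w\in W^{1,p}_0(\Om\sm D_\rho(X)),
\end{cases}
$$
extended by zero. Its integral is the \textit{compliance} of a uniformly loaded membrane supported on the discs. The \textit{optimal compliance location problem} is
\be\label{problem}
\inf\left\{\int_\Om w_{X,\rho}\,dx\ :\ \#X\le n\right\},\qquad \rho=cn^{-1/2},
\ee
where $c>0$ is fixed and $n\to+\infty$. For $p>2$ points have positive capacity and $c=0$ is allowed as well.

Buttazzo, Santambrogio and Varchon \cite{BSV} introduced this problem for $p=2$; see \cite{Na} for the $p$-Laplacian. They described the limit density of the discs by a $\Gamma$-limit. Its integrand contains an unknown function, which encodes the best microscopic pattern. The conjecture that goes by their names asserts that this pattern is the honeycomb. The formal limit $p=+\infty$ is the minimization of the average distance to $n$ points, for which hexagons are optimal by the theorems of Fejes T\'oth \cite{FT} and Morgan and Bolton \cite{MB}. Briani and Bucur \cite{BB} proved that hexagons also maximize the mean-to-max ratio of the distance function, and they pointed out that the conjecture on \eqref{problem} was open for every finite $p$. The purpose of this paper is to prove it for all $p$ and all $c$.

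Two recent developments are close to this question. Bucur, Buttazzo and de Villeroch\'e \cite{BBV} extended the Delaunay approach of \cite{BB} to the \textit{maximization} of the mean torsion under an inradius constraint, for $p=2$ and small, well separated discs. There one needs an upper bound, which is obtained by cutting the domain into triangles with Neumann conditions. Problem \eqref{problem} requires a lower bound, hence a test function which is continuous across the cells of an arbitrary configuration. Secondly, for $p=2$ and $c\to0$ the problem degenerates into the minimization of the Coulomb renormalized energy of Sandier and Serfaty \cite{SS}. Computer-assisted proofs of the optimality of the triangular lattice for that energy have been given in the preprints \cite{OA1,OA2} and announced in \cite{MS}. They rely on the explicit form of the interaction. The compliance is not a sum of pair interactions, and it is not explicitly known even for the lattice.

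The outline of our argument is that of the Voronoi-cell proofs \cite{OA1,MS}. One transplants the solution for the regular hexagon to the triangles of the Voronoi diagram, matching rays of equal length and continuing by a constant beyond the circumradius. One then bounds the energy by a linear combination of areas, angles and numbers of edges, and concludes with Euler's formula, as in \cite{FT}. There are two new ingredients. The first is that we transplant by a \textit{$1$-Lipschitz map}, which folds the plane into one twelfth of the hexagon and depends only on the configuration. (Rearranging sectors by rigid motions is also the idea of Dubinin's dissymmetrization \cite{Du}.) This turns the problem into an inequality for the integral of one fixed function, the Lagrangian density of the hexagonal solution. The second is that this density is, up to a constant, the \textit{least eigenvalue of the Hessian} of the Airy potential of the stress-energy tensor. Together with a monotonicity property of the hexagonal solution, this fact replaces all numerical information.

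The method also covers the first eigenvalue, whose maximization is a classical question on the placement of traps (see \cite{KTW}). For $1\le q\le p$ we set
\be\label{lambda}
\la_{p,q}(\Om,X,\rho)=\inf\left\{\Big(\avint_\Om|\nabla u|^p\Big)\Big(\avint_\Om|u|^q\Big)^{-p/q}:\ u\in W^{1,p}_0(\Om\sm D_\rho(X)),\ u\ne0\right\},
\ee
where $\avint$ is the mean value. We use the same definition when $\Om$ is a flat torus. Thus $\la_{p,p}$ is the first eigenvalue of the $p$-Laplacian, while
\be\label{compliance}
\avint_\Om w_{X,\rho}=\la_{p,1}(\Om,X,\rho)^{-1/(p-1)}.
\ee
Let $\Lambda$ be the triangular lattice generated by $(\sqrt3,0)$ and $(\sqrt3/2,3/2)$. Its Voronoi cell at the origin $O$ is a regular hexagon $H$ of side $1$ and area $|H|=3\sqrt3/2$. Throughout the paper we assume
\be\label{range}
1<p<+\infty,\qquad 1\le q\le p,\qquad 0\le r<1,\qquad r>0\ \hbox{ if }p\le2.
\ee
This excludes only trivial radii, since $D_1(\Lambda)=\R^2$. The constant of the hexagonal cell is
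\be\label{cell}
\mu_{p,q}(r)=\min\left\{\Big(\avint_H|\nabla u|^p\Big)\Big(\avint_H|u|^q\Big)^{-p/q}:\ u\in W^{1,p}(H)\sm\{0\},\ u=0\hbox{ on }H\cap D_r(O)\right\}.
\ee

\medskip
\noindent{\bf Plan of the paper.} Section \ref{scell} studies the minimizer of \eqref{cell}, and Section \ref{stri} derives some inequalities on right triangles. In Section \ref{storus} we construct the folding map and prove the first main result.

\begin{theo}\label{torus}
Assume \eqref{range}. Let $n\ge1$, let $\T$ be any flat two-dimensional torus of area $n|H|$, and let $X\subset\T$ consist of $n$ points. Then
$$\la_{p,q}(\T,X,r)\le\mu_{p,q}(r).$$
Equality holds if and only if the lift of $X$ to $\R^2$ is congruent to $\Lambda$.
\end{theo}

We call a point $x$ of a discrete set \textit{$\delta$-regular} if its Voronoi cell is a hexagon such that the lengths of the sides and the distances from $x$ to the vertices all lie in $[1-\delta,1+\delta]$. Section \ref{sdomain} contains the proof of the second main result.

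\begin{theo}\label{domain}
Assume \eqref{range}. Let $\Om\subset\R^2$ be a nonempty bounded open set with $|\pa\Om|=0$, and let $\eps_n=\sqrt{|\Om|/(n|H|)}$. Then
$$\lim_{n\to+\infty}\ \eps_n^p\sup_{\#X\le n}\la_{p,q}(\Om,X,r\eps_n)=\mu_{p,q}(r),$$
and the limit is achieved by portions of triangular lattices. Conversely, suppose that $\#X_n\le n$ and $\eps_n^p\la_{p,q}(\Om,X_n,r\eps_n)\to\mu_{p,q}(r)$. Then, for every $\delta>0$, the set $\eps_n^{-1}X_n$ has $n-o(n)$ points which are $\delta$-regular.
\end{theo}

By \eqref{compliance}, the case $q=1$, $r=c\sqrt{|H|/|\Om|}$ is the conjecture. In Section \ref{sfurther} we identify the $\Gamma$-limit of \cite{BSV} and recover the Coulomb inequality of \cite{OA1,MS}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries and the hexagonal cell}\label{scell}

We write $\mu=\mu_{p,q}(r)$, $p'=p/(p-1)$, $D=D_r(O)$ and
$$a=\frac{\sqrt3}{2},\qquad M=(a,0),\qquad V=\Big(a,\frac12\Big).$$
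The closed triangle $T=OMV$ is one twelfth of $H$. The reflections in its sides generate a tiling of the plane, and we extend functions from $T$ to $\R^2$ by these reflections. Let
$$\W=\{u\in W^{1,p}(T):\ u=0\hbox{ on }T\cap D\}.$$
The constant $\mu$ is also the minimum over $\W\sm\{0\}$ of the quotient in \eqref{cell}, with $T$ in place of $H$. One inequality follows by reflection. For the other, one adds the inequalities on the twelve triangles and uses the convexity of $s\mapsto s^{p/q}$. The same argument gives
\be\label{bracket}
\avint_E|\nabla u|^p\ge\mu\Big(\avint_E|u|^q\Big)^{p/q}
\ee
whenever $E$ is a finite union of Voronoi cells of $\Lambda$ and $u$ vanishes on $D_r(\Lambda)$. We shall often use that
\be\label{young}
\frac{s^q}{q}-\frac{s^p}{p}\le\frac1q-\frac1p\qquad\hbox{for }s\ge0.
\ee

We recall the regularity facts we need. Let $\eps\ge0$, and let $w$ be a periodic weak solution of $-\dive((\eps+|\nabla w|^2)^{(p-2)/2}\nabla w)=g$ outside $D_r(\Lambda)$, vanishing on $D_r(\Lambda)$, with $|g|\le C(1+|w|^{p-1})$. Then $w$ is bounded and continuous in $\R^2$ \cite{LU}. It is $C^1$ outside the discs \cite{DB,To} and, for $r>0$, up to the smooth part of their boundary \cite{Li}. If $\eps=0$ and $D_\rho(x)$ does not meet $D_r(\Lambda)$, then
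\be\label{interior}
|\nabla w(x)|\le C\Big(\rho^{-1}\sup_{D_\rho(x)}|w|+(\rho\|g\|_\infty)^{1/(p-1)}\Big).
\ee

We order the points of $T$ by
$$y\preceq y'\quad\Longleftrightarrow\quad |y|\le|y'|\ \hbox{ and }\ |y-V|\ge|y'-V|.$$
Since $T$ lies in the disc of diameter $OV$, we have
\be\label{thales}
x\cdot(V-x)\ge0,\quad\hbox{that is}\quad |x|^2+|x-V|^2\le1,\qquad\hbox{for }x\in T.
\ee

\begin{lemm}\label{monotone}
There is a continuous function $U\in\W$, positive in $T\sm D$ and nondecreasing for $\preceq$, such that
$$\avint_TU^q=1,\qquad\avint_T|\nabla U|^p=\mu,\qquad-\Delta_pU=\mu U^{q-1}\ \hbox{ in }\R^2\sm D_r(\Lambda).$$
Moreover $|\nabla U(x)|\le C|x|^{-1/(p-1)}$ in $T\sm D$.
\end{lemm}

\begin{proof}
Let $\C$ be the set of nonnegative measurable functions on $T$ which are nondecreasing for $\preceq$ outside a null set. It is closed under almost everywhere convergence.

\smallskip
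\noindent\textbf{Step 1:} We show that for $g\in\C\cap L^{p'}(T)$ the minimizer $w$ in $\W$ of $\int_T(\frac1p|\nabla u|^p-gu)$ belongs to $\C$. We may truncate $g$ and replace $|\nabla u|^p$ by $(\eps+|\nabla u|^2)^{p/2}$, because the minimizers of the modified problems converge to $w$ in $L^p$. Then $w$ is nonnegative, continuous, and $C^1$ outside the discs.

Suppose that $\max\{w(y)-w(y'):y\preceq y'\}>0$, and choose a maximizing pair with $|y|$ as small as possible. Then $y\neq y'$ and $r<|y|\le|y'|$. Let $\sigma$ be the reflection exchanging $y$ and $y'$. For $x\in\R^2$ let $\bar x$ be the point of $T$ corresponding to $x$ in the tiling. Thus $|\bar x|$ is the distance from $x$ to $\Lambda$, and $|\bar x-V|$ is the distance from $x$ to the set of vertices of the hexagons. We claim that
\be\label{persist}
\bar x\preceq\overline{\sigma x}\qquad\hbox{for all $x\in\R^2$ near }y.
\ee
Strict inequalities in $y\preceq y'$ persist by continuity. If $|y|=|y'|$, then $\sigma$ fixes $O$ and $y'_1<y_1\le a$. So $y'$ is interior to $H$, and $|\overline{\sigma x}|=|\sigma x|=|x|\ge|\bar x|$. If $|y-V|=|y'-V|$, then $\sigma$ fixes $V$ and $y_2>y_2'\ge0$. So $V$ is the only vertex nearest to $y$, and $|\bar x-V|=|x-V|=|\sigma x-V|\ge|\overline{\sigma x}-V|$. This proves \eqref{persist}.

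It follows that $w-w\circ\sigma$ has a local maximum at $y$. Near $y$ this function satisfies
$$-\dive\big(\mathsf a(x)\nabla(w-w\circ\sigma)\big)=g-g\circ\sigma\le0$$
with a bounded, uniformly elliptic matrix $\mathsf a$. By the strong maximum principle \cite[Theorem 8.19]{GT} it is constant near $y$. Taking $x=(1-s)y$ with $s>0$ small, we find a maximizing pair $(x,\overline{\sigma x})$ with $|x|<|y|$, a contradiction.

\smallskip
\noindent\textbf{Step 2:} Let $U$ minimize the quotient on $\C\cap\W\sm\{0\}$, with $\avint_TU^q=1$ and minimum value $\mu'\ge\mu$. Put $g=\mu'U^{q-1}$ (with $g=\mu'$ if $q=1$). For $u\in\C\cap\W$ and $s=(\avint_T u^q)^{1/q}$, H\"older's inequality gives
$$\avint_T\Big(\frac1p|\nabla u|^p-gu\Big)\ge\mu'\Big(\frac{s^p}{p}-s\Big)\ge\mu'\Big(\frac1p-1\Big),$$
with equality for $u=U$. By Step 1, $U$ is the minimizer of the left-hand side in the whole of $\W$. Hence $-\Delta_pU=\mu'U^{q-1}$ outside the discs, and $U>0$ in the connected set $T\sm D$ by the strong minimum principle.

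We now use a Picone argument as in \cite{BF}. For bounded $u\in\W$, $u\ge0$, and $\psi=u^q(U+\eps)^{1-q}$, Young's inequality gives $|\nabla U|^{p-2}\nabla U\cdot\nabla\psi\le|\nabla u|^q|\nabla U|^{p-q}$. Testing the equation with $\psi$ and letting $\eps\to0$, we get
$$\mu'\avint_Tu^q\le\Big(\avint_T|\nabla u|^p\Big)^{q/p}(\mu')^{1-q/p}.$$
Therefore $\mu'=\mu$.

\smallskip
\noindent\textbf{Step 3:} In $\{|x|<2\}\sm D_r(\Lambda)$ we compare $U$ with the supersolution $C\int_r^{|x|}(5/\rho-\rho)^{1/(p-1)}d\rho$, for $C$ large. This gives $U\le C(|x|-r)$ if $r>0$, and $U\le C|x|^{(p-2)/(p-1)}$ if $r=0$. The gradient bound follows from \eqref{interior} with $\rho=(|x|-r)/2$.
\end{proof}

We use polar coordinates $(\rho,\vp)$ about $O$, so that $0\le\vp\le\pi/6$ in $T$. We also use polar coordinates $(t,\omega)$ about $V$, given by $x=V-t(\sin\omega,\cos\omega)$ with $0\le\omega\le\pi/3$. The corresponding orthonormal frames are $(e_\rho,e_\vp)$ and $(e_t,e_\omega)$. In the interior of $T$ the pair $(\rho,t)$ is a system of coordinates. So, by Lemma \ref{monotone}, $\nabla U(x)$ is a combination of $x$ and $V-x$ with nonnegative coefficients. In view of \eqref{thales}, every such combination $\nu$ satisfies
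\be\label{cone}
\nu\cdot e_\rho\ge0,\qquad\nu\cdot e_\vp\ge0,\qquad\nu\cdot e_t\le0,\qquad\nu\cdot e_\omega\le0.
\ee

Let $F(u)=\mu|u|^q/q$. We define on $T$
$$L=F(U)-\frac1p|\nabla U|^p\quad(L=0\hbox{ on }T\cap D),\qquad K=L-L_0,$$
where $L_0$ is the mean value of $L$ on the side $MV$. On the two legs of $T$ we set
$$m(s)=\int_s^{1/2}K(a,s')\,ds',\qquad N(z)=-K(z,0),$$
so that $m(0)=m(1/2)=0$. Finally, let
$$A_0=\int_0^{1/2}m(s)\,ds,\qquad N_0=L_0-F(U(M)).$$
If $x\in T$ and $|x-V|\ge1/2$, then $x\preceq M$ by \eqref{thales}. Hence
\be\label{far}
K(x)\le-N_0\quad\hbox{if }|x-V|\ge\tfrac12,\qquad\hbox{and in particular}\quad N\ge N_0.
\ee

\begin{lemm}\label{edge}
The function $m(s)/(\frac12-s)$ is positive and nondecreasing on $(0,\frac12)$. Moreover $K(V)>0$ and $N_0\ge8A_0>0$.
\end{lemm}

\begin{proof}
The function $\eta(t)=U(a,\frac12-t)$ is Lipschitz and nonincreasing on $[0,\frac12]$. It is not constant: otherwise $U$ would be constant on $\{M\preceq x\preceq V\}$, contradicting the equation near $V$. By symmetry $\nabla U$ is tangent to $MV$, so on this side $L$ equals $\ell(t):=F(\eta(t))-|\eta'(t)|^p/p$.

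Let $\eta(t)>0$. We integrate the equation over the sector of center $V$ and radius $t$ with $0<\omega<\eps$. The outward flux of $|\nabla U|^{p-2}\nabla U$ vanishes on $\{\omega=0\}$, and it is nonpositive on $\{\omega=\eps\}$ by \eqref{cone}. Dividing by $\eps$ and letting $\eps\to0$, we obtain the case $j=1$ of
$$t^j|\eta'(t)|^{p-1}\le\int_0^tF'(\eta(s))\,s^j\,ds,\qquad j=0,1.$$
The case $j=0$ follows, with strict inequality for $t>0$. We multiply by $|\eta'|$ and integrate. Since $F'(u)(u-u')\le q(F(u)-F(u'))$ for $0\le u'\le u$, and $q\le p$, we get
$$\int_0^t|\eta'|^ps^j\,ds\le\int_0^tF'(\eta(s))\big(\eta(s)-\eta(t)\big)s^j\,ds\le p\int_0^t\big(F(\eta(s))-F(\eta(t))\big)s^j\,ds.$$
In other words,
\be\label{means}
\int_0^t\big(\ell(s)-F(\eta(t))\big)s^j\,ds\ge0\qquad\hbox{for }0<t\le\tfrac12,\ j=0,1,
\ee
and the inequality is strict for $j=0$, $t=\frac12$.

Let $\bar\ell(t)$ be the mean of $\ell$ on $(0,t)$. By \eqref{means} with $j=0$, we have $t\bar\ell'=\ell-\bar\ell\le F(\eta)-\bar\ell\le0$, with strict inequality near $t=\frac12$. Since $m(\frac12-t)/t=\bar\ell(t)-\bar\ell(\frac12)$, the first assertion follows, and letting $t\to0$ gives $K(V)>0$. Finally, \eqref{means} with $j=1$ and $t=\frac12$ reads
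$$0\le\int_0^{1/2}\big(K(a,s)+N_0\big)\Big(\frac12-s\Big)ds=\frac{N_0}{8}-A_0.\qedhere$$
\end{proof}

The next lemma carries this information from the boundary to the interior of $T$.

\begin{lemm}\label{airy}
There is $A\in C^{1,1}_{\rm loc}(T\sm\{O\})$ such that $\nabla^2A\ge K\,\mathrm{Id}$ almost everywhere, and:
\begin{enumerate}[(i)]
\item $A(a,s)=\int_s^{1/2}m$, \ $\nabla A(a,s)=(0,-m(s))$ \ and \ $\nabla A(z,0)=(\int_z^aN,0)$;
\item $A\le A_0$ in $T\cap D_{1/2}(V)$;
\item the function $B(x)=x\cdot\nabla A(x)-A(x)$ extends continuously to $T$, is nonincreasing in $\vp$ for fixed $\rho$, and satisfies
$$Q(x):=B(O)+\int_0^{|x|}K\Big(\rho\frac{x}{|x|}\Big)\rho\,d\rho\ \le\ B(x),$$
with equality on the sides $OM$ and $OV$.
\end{enumerate}
\end{lemm}

\begin{proof}
By \eqref{young}, $U$ maximizes $\int_T(F(u)-|\nabla u|^p/p)$ in $\W$. Inner variations show that the stress-energy tensor
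$$S=K\,\mathrm{Id}+|\nabla U|^{p-2}\nabla U\otimes\nabla U$$
has zero distributional divergence in the interior of $T\sm D$. If $r>0$, we extend it to $T\cap D$ by
$$S=-L_0\,\mathrm{Id}+\frac{r\,k_0(\vp)}{\rho}\,e_\rho\otimes e_\rho.$$
Here $k_0(\vp)$ is the outer limit of $|\nabla U|^p/p'$ at the point with polar coordinates $(r,\vp)$ if this point is interior to $T$, and $k_0(\vp)=0$ otherwise. This field is divergence free. On the arc of $\pa D$ inside $T$, the two traces of $Se_\rho$ both equal $(k_0-L_0)e_\rho$. Hence $\dive S=0$ in the whole interior of $T$. Moreover $S$ is bounded away from $O$, and
$$S=K\,\mathrm{Id}+k\,\nu\otimes\nu,$$
where $k\ge0$ and $\nu$ is a unit vector satisfying \eqref{cone}.

A symmetric divergence free field on a convex planar set has an Airy potential: there is $A$ with $A_{11}=S_{22}$, $A_{22}=S_{11}$, $A_{12}=-S_{12}$. We normalize it by $A(V)=0$ and $\nabla A(V)=0$. Then
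\be\label{hessian}
\nabla^2A=K\,\mathrm{Id}+k(\mathrm{Id}-\nu\otimes\nu)\ge K\,\mathrm{Id}.
\ee
In $T\sm D$ this Hessian is continuous up to the sides, to which $\nabla U$ is tangent. In $T\cap D$ we have $\pa_\rho\nabla A=Ke_\rho$, and this holds on every ray because $\nabla A$ is continuous. Also, $k=0$ near the points of $MV$ interior to $D$, if there are any. Thus $\pa_e\nabla A=Ke$ along each side of $T$, where $e$ is the unit tangent. Integrating from $V$ to $M$, where $m(0)=0$, and then towards $O$, we get (i).

By \eqref{hessian} and \eqref{cone},
$$\pa_t(\nabla A\cdot e_\omega)=-k(\nu\cdot e_t)(\nu\cdot e_\omega)\le0.$$
Since $\nabla A(V)=0$, it follows that $A$ is nonincreasing in $\omega$ in the sector $T\cap D_{1/2}(V)$. On $\{\omega=0\}$ we have $A\le A_0$ because $m\ge0$. This proves (ii).

Finally, $\nabla B=(\nabla^2A)x$. Near $O$ this is bounded if $r>0$. If $r=0$ it is at most $C|x|^{1-p'}$, with $p'<2$. So $B$ is continuous at $O$. We have $\pa_\rho B\ge\rho K$, with equality on $OM$ and $OV$, and $\pa_\vp B=-\rho^2k(\nu\cdot e_\rho)(\nu\cdot e_\vp)\le0$. This proves (iii).
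\end{proof}

For $0\le R\le1$, let $\gamma(R)$ be the point of $OM\cup MV$ at distance $R$ from $O$, and put $b(R)=B(\gamma(R))$. For $0\le\vp\le\pi/6$ and $s=a\tan\vp$, put
$$G(\vp)=-B(a,s)=s\,m(s)+A(a,s).$$
This function is positive for $\vp<\pi/6$. Lemma \ref{airy} gives
\be\label{bprop}
Q(x)\le b(|x|)\ \hbox{ in }T,\qquad b(R)=-A_0+\int_R^aN(\rho)\rho\,d\rho\ \hbox{ on }[0,a],\qquad b\le0\ \hbox{ on }[a,1].
\ee
In particular $b$ is decreasing on $[0,a]$, and $B(O)=b(0)\ge-A_0+3N_0/8>0$.

The reference value for all our estimates is
$$\E_0=\int_TK+\frac\pi6B(O)=\int_0^{\pi/6}Q(a,a\tan\vp)\,d\vp.$$
Since $Q(a,a\tan\vp)\le-G(\vp)$, for $0\le\beta_1\le\beta_2\le\pi/6$ we have
\be\label{sector}
\int_{T\cap\{\beta_1<\vp<\beta_2\}}K+(\beta_2-\beta_1)B(O)\ \ge\ \E_0+\int_0^{\beta_1}G+\int_{\beta_2}^{\pi/6}G.
\ee
We shall use two elementary bounds, proved in Lemma \ref{numbers} of the Appendix:
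\be\label{twonumbers}
\int_\beta^{\pi/6}G\ge0.31\,A(a,a\tan\beta)\quad\hbox{for }0\le\beta\le\frac\pi6,\qquad\int_0^{\pi/2}(1-6\sin^2\tau)^+d\tau\le0.3.
\ee
The first one, with $\beta=0$, implies
\be\label{negative}
\E_0\le-0.31A_0<0,\qquad\hbox{and hence}\quad\int_TK<0.
\ee

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Inequalities on right triangles}\label{stri}

In this section $y\in T\sm\{O\}$ has polar coordinates $(R,\beta)$, and $\beta\le\theta<\pi/2$. We write
$$\tau=\theta-\beta,\qquad h=R\cos\theta.$$
Let $f$ be the point with polar coordinates $(h,-\tau)$, and let $\Delta(y,\theta)$ be the triangle $Ofy$. It has a right angle at $f$ and the angle $\theta$ at $O$; see Figure \ref{fig}. The leg $[y,f]$ meets $OM$ at $Z=(z,0)$, where $z=h/\cos\tau=y_1-y_2\tan\tau$. In particular $h\le z\le y_1$ and $h\le y_1\cos\tau$. We define
$$P(x)=x\ \hbox{ if }x_2\ge0,\qquad P(x)=(|x|,0)\ \hbox{ if }x_2<0.$$
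Then $P$ is a $1$-Lipschitz map from $\Delta(y,\theta)$ into $T$, and we set
$$\E(y,\theta)=\int_{\Delta(y,\theta)}K\circ P+\theta B(O).$$
Notice that $\E(V,\pi/6)=\E_0$.

\begin{figure}[h]
\begin{tikzpicture}[scale=4.2]
\fill[gray!20] (0,0)--(0.752,0.274)--(0.513,-0.239)--cycle;
\draw (0,0)--(0.866,0)--(0.866,0.5)--cycle;
\draw[thick] (0,0)--(0.752,0.274)--(0.513,-0.239)--cycle;
\node[left] at (0,0) {$O$};
\node[right] at (0.866,0) {$M$};
\node[right] at (0.866,0.5) {$V$};
\node[right] at (0.752,0.274) {$y$};
\node[below] at (0.513,-0.239) {$f$};
\node[below right] at (0.61,0) {$Z$};
\begin{scope}[shift={(1.4,0.08)}]
\fill[gray!40] (0.885,0)--(0.951,0.309)--(0.939,-0.252)--cycle;
\draw[thick] (0,0)--(0.951,0.309)--(0.939,-0.252)--cycle;
\draw (0,0)--(0.885,0);
\draw (0.951,0.309)--(0.885,0)--(0.939,-0.252);
\node[left] at (0,0) {$x$};
\node[right] at (0.951,0.309) {$v$};
\node[right] at (0.939,-0.252) {$v'$};
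\node[above left] at (0.885,0) {$w$};
\node[right] at (0.945,0) {$Y$};
\end{scope}
\end{tikzpicture}
\caption{\textit{Left: the triangles $T$ and $\Delta(y,\theta)$. Right: the subdivision used for a long edge in Section \ref{storus}.}}\label{fig}
\end{figure}

\begin{lemm}\label{derivative}
The function $\theta\mapsto\E(y,\theta)$ is locally absolutely continuous, and for almost every $\theta$
\be\label{der1}
\pa_\theta\E(y,\theta)\ge-A_0(1-6\sin^2\tau)^+.
\ee
If $y\in MV$, then also
\be\label{der2}
\pa_\theta\E(y,\theta)\ge6A_0\sin^2\tau-A(y),
\ee
and for every $\theta$ the integral of $K$ over the triangle $yMZ$ is nonpositive.
\end{lemm}

\begin{proof}
We parametrize $[y,f]$ by arclength, $x(t)=y-t(\sin\tau,\cos\tau)$. As $\theta$ increases, the leg $[O,f]$ turns outwards about $O$ and the leg $[y,f]$ turns inwards about $y$, both at unit speed. Polar coordinates about these two points give
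\be\label{formula}
\pa_\theta\E=b(h)-\int_0^{|y-f|}K(P(x(t)))\,t\,dt.
\ee
For almost every $\theta$ we have $K(x(t))\le\frac{d^2}{dt^2}A(x(t))$ almost everywhere on $[y,Z]$. Integrating by parts and using Lemma \ref{airy}(i), we obtain
\be\label{chord}
\begin{split}
\int_0^{|y-Z|}K(x(t))\,t\,dt&\le A(y)-A(Z)+\nabla A(Z)\cdot(Z-y)\\
&=A(y)-A_0+\int_z^a(\rho-y_1)N(\rho)\,d\rho.
\end{split}
\ee
If $y\in MV$ the last expression is nonpositive. Integration in $\theta$ then proves the assertion on the triangle $yMZ$.

On $[Z,f]$ we have $K\circ P\le-N_0$. Moreover $|y-f|^2-|y-Z|^2=2y_1z-z^2-h^2$. So \eqref{formula}, \eqref{chord} and \eqref{bprop} yield
\be\label{der3}
\begin{split}
\pa_\theta\E&\ge-A(y)+\int_h^zN\rho\,d\rho+y_1\int_z^aN\,d\rho+\frac{N_0}{2}(2y_1z-z^2-h^2)\\
&\ge-A(y)+N_0(ay_1-h^2)\ \ge\ -A(y)+8A_0(ay_1-y_1^2\cos^2\tau).
\end{split}
\ee
For $y_1=a$ this is \eqref{der2}.

To prove \eqref{der1}, suppose first that $|y-V|\le1/2$. Then $A(y)\le A_0$ and $a/2\le y_1\le a$. By concavity in $y_1$ we have $ay_1-y_1^2\cos^2\tau\ge a^2\min\{\sin^2\tau,1/4\}$, and \eqref{der1} follows from \eqref{der3}.

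Suppose now that $|y-V|>1/2$. Then $R\le a$. Both coordinates decrease along $[y,Z]$, so this segment stays outside $D_{1/2}(V)$. By \eqref{far}, $K\circ P\le-N_0$ on all of $[y,f]$. Using \eqref{formula} and $h\le R\cos\tau$, we get
$$\pa_\theta\E\ge-A_0+\frac{N_0}{2}(a^2+R^2-2h^2)\ge-A_0+4A_0(a^2-R^2\cos2\tau)\ge-A_0+A_0\min\{6\sin^2\tau,3\},$$
which again gives \eqref{der1}.
\end{proof}

We say that the pair $(y,\theta)$ is \textit{admissible} if either $\beta=0$, or
$$\theta>\beta\quad\hbox{and}\quad y_2+(a-y_1)\cot\tau\le\tfrac12.$$
The last condition means that the line through $f$ and $y$ meets the side $MV$. An admissible pair remains admissible when $\theta$ is increased.

\begin{prop}\label{triangles}
The following inequalities hold.
\begin{enumerate}[(i)]
\item If $y\in OM\cup MV$, then $\E(y,\theta)\ge\E_0$. If $\E(y,\theta)\to\E_0$ along a sequence of such pairs, then $y\to V$ and $\theta\to\pi/6$.
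\item If $\beta\le\theta\le\theta'<\pi/2$, then $\E(y,\theta')-\E(y,\theta)\ge\E_0$.
\item If $(y,\theta)$ is admissible and $\theta\ge\pi/6$, then $\E(y,\theta)\ge\E_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $y\in MV$. By \eqref{sector} and \eqref{twonumbers}, $\E(y,\beta)\ge\E_0+0.31A(y)$. We integrate \eqref{der2} and use $0\le A(y)\le A_0$ together with \eqref{twonumbers}:
$$\E(y,\theta)-\E_0\ge0.31A(y)+\int_0^\tau\big(6A_0\sin^2\tau'-A(y)\big)d\tau'\ge0.01A(y).$$
If the left-hand side tends to zero, then $A(y)\to0$, so that $y\to V$. The middle expression then shows that $\tau\to0$. If $y\in OM$, the monotonicity of $b$ on $[0,a]$ gives
$$\E(y,\theta)=\int_0^\theta b\Big(\frac{R\cos\theta}{\cos\psi}\Big)d\psi\ge\E(M,\theta)\ge\E_0+0.01A_0.$$

(ii) By \eqref{der1}, \eqref{twonumbers} and \eqref{negative}, the difference is at least $-0.3A_0\ge\E_0$.

(iii) By (i) we may assume $\beta>0$. The line through $f$ and $y$ meets $MV$ at a point $y^*$ with polar angle $\beta^*\in[\beta,\pi/6]$. For $-\tau\le\vp\le\beta^*$, let $x_\vp$ be the point of this line with polar angle $\vp$. Then $|x_\vp|$ increases with $\vp$, and
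$$\E(y,\theta)=\int_{-\tau}^0b(|x_\vp|)\,d\vp+\int_0^{\beta^*}Q(x_\vp)\,d\vp-\int_\beta^{\beta^*}Q(x_\vp)\,d\vp.$$
By \eqref{bprop}, in the last integral we have $Q(x_\vp)\le b(|x_\vp|)\le b(R)^+$.

If $b(R)\le0$, it follows that $\E(y,\theta)\ge\E(y^*,\beta^*+\tau)$, and we conclude by (i). If $b(R)>0$, then $R<a$ and the first integral is at least $\tau b(R)$. The second integral equals $\E(y^*,\beta^*)$ minus the integral of $K$ over the triangle $y^*MZ$. By (i) and Lemma \ref{derivative} it is at least $\E_0$. Hence
$$\E(y,\theta)\ge\E_0+(\tau+\beta-\beta^*)\,b(R)=\E_0+(\theta-\beta^*)\,b(R)\ge\E_0.\qedhere$$
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{torus}: the folding map}\label{storus}

We identify a finite subset $X$ of a flat torus with its periodic lift to $\R^2$. Voronoi cells are taken in $\R^2$, and all objects are counted modulo the periods. Let $n_\delta(X)$ be the number of points of $X$ which are not $\delta$-regular.

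\begin{prop}\label{folding}
Let $X$ be a set of $n\ge1$ points in a flat torus $\T$ of any area. There is a $1$-Lipschitz map $\Pi:\T\to T$, independent of $p,q,r$, such that $\Pi^{-1}(O)=X$ and
\be\label{main}
\int_\T K\circ\Pi\ge n\int_HK+\kappa\,n_\delta(X)\qquad\hbox{for every }\delta>0,
\ee
where $\kappa=\kappa(p,q,r,\delta)>0$. If the cell of $x\in X$ is a regular hexagon of side $1$ centered at $x$, then the integral of $K\circ\Pi$ over this cell is $\int_HK$.
\end{prop}

\begin{proof}
Let $d=\dist(\cdot,X)$. A Voronoi edge $e$ separates the cells of two points of $X$, which are mirror images in the line of $e$. We denote either of them by $x$. The \textit{foot} $f_e$ is the projection of $x$ on this line, and $h_e=|x-f_e|$. We call $e$ \textit{short} if $h_e<a$ and \textit{long} otherwise. For $v,v'\in e$, let $\Theta(v,v')$ be the angle at $x$ of the triangle $xvv'$, and let
$$\theta_{v,e}=\arccos\big(h_e/d(v)\big).$$
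If the segment $e\cap\{d\le1\}$ has positive length, we call it the \textit{core} of $e$, and we call its endpoints \textit{nodes}. A node $v$ with $d(v)<1$ is a Voronoi vertex, and every edge at $v$ has a core ending at $v$.

\smallskip
\noindent\textbf{Step 1:} We choose the images of the nodes. A node $v$ is called \textit{exceptional} if there is a short edge $e$ whose core $[v,v^+]$ does not contain $f_e$ and satisfies $d(v)<d(v^+)$.

Such a node is a Voronoi vertex, of some degree $k\ge3$. The $k$ points of $X$ nearest to $v$ divide a circle into arcs of angles $2\alpha_1,\dots,2\alpha_k$, with $\sum\alpha_j=\pi$. The edge $e_j$ leaves $v$ along the bisector of the $j$-th arc. Its foot is at signed distance $d(v)\cos\alpha_j$ from $v$, and $h_{e_j}=d(v)\sin\alpha_j$. If $e=e_k$, then $\alpha_k>\pi/2$. Hence $e$ and $v^+$ are unique, and $\alpha_1+\dots+\alpha_{k-1}<\pi/2$. We have $\theta_{v,e_j}=\pi/2-\alpha_j$ for $j<k$, and $\theta_{v,e_k}=\pi/2-\sum_{j<k}\alpha_j$. Numbering the edges so that $\alpha_{k-1}$ is the largest of $\alpha_1,\dots,\alpha_{k-1}$, we obtain
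\be\label{angles}
\theta_{v,e_j}>\theta_{v,e_k}\ \hbox{ for }j\le k-1,\qquad\theta_{v,e_j}>\frac\pi4\ \hbox{ for }j\le k-2.
\ee
In particular, all edges at an exceptional node are short.

To each node $v$ we assign a point $y_v$ with polar coordinates $(d(v),\beta_v)$, as follows:
$$y_v=\gamma(d(v))\ \hbox{ if $v$ is not exceptional},\qquad\beta_v=\big(\beta_{v^+}-\Theta(v,v^+)\big)^+\ \hbox{ if $v$ is exceptional}.$$
The recursion terminates, because $d(v^+)>d(v)$ and $d$ takes finitely many values on the nodes. We claim that
\be\label{claim}
y_v\in T,\ \hbox{ and $(y_v,\theta_{v,e})$ is admissible for every short edge $e$ whose core ends at $v$.}
\ee
If $v$ is not exceptional, then either $y_v\in OM$, or $y_v\in MV$ and $\theta_{v,e}>\arccos(a/d(v))=\beta_v$. So the claim holds.

Let $v$ be exceptional, and assume the claim for $v^+$. Consider the isometry from the triangle $xf_{e_k}v^+$ onto $\Delta(y_{v^+},\theta_{v^+,e_k})$ which sends $x,f_{e_k},v^+$ to $O,f,y_{v^+}$. It takes $v$ to a point of the leg $[y_{v^+},f]$, and $P$ takes this point to $y_v$. Thus $y_v\in T$. Either $\beta_v=0$, or $y_v$ lies on that leg, whose line meets $MV$, and $\Delta(y_v,\theta_{v,e_k})$ has the same vertex $f$. In both cases $(y_v,\theta_{v,e_k})$ is admissible. By \eqref{angles}, so are the other pairs at $v$. This proves \eqref{claim}.

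\smallskip
\noindent\textbf{Step 2:} We define $\Pi$ on the triangle $\Delta_e$ with base $e$ and apex $x$, in the same way on the two sides of $e$. Over the part of $e$ outside the core (over all of $e$, if there is no core) we put
\be\label{outside}
\Pi(\xi)=\min\{|\xi-x|,1\}\,V.
\ee
It remains to treat the triangle $xvv'$ over a core $[v,v']$. We write $\Theta=\Theta(v,v')$.

\smallskip
\textit{(a) The edge is short and $f_e\in[v,v']$.} We map the right triangle $xf_ev$ isometrically onto $\Delta(y_v,\theta_{v,e})$, with $x\mapsto O$ and $v\mapsto y_v$, and compose with $P$. We do the same with $v'$. The two maps agree on $[x,f_e]$, where they equal $(|\xi-x|,0)$.

\smallskip
\textit{(b) The edge is short and $f_e\notin[v,v']$.} Say that $v'$ is exceptional and $v=(v')^+$. We take the map of (a) on $xf_ev$ and restrict it to $xvv'$.

\smallskip
\textit{(c) The edge is long.} Neither node is exceptional, so $y_v=(a,s)$ and $y_{v'}=(a,s')$ lie on $MV$. Write $\beta,\beta'$ for $\beta_v,\beta_{v'}$ and $\theta,\theta'$ for $\theta_{v,e},\theta_{v',e}$. The function $\arccos(h/R)$ decreases with $h$, while its derivative in $R$ increases with $h$. Since $h_e\ge a$,
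$$|\beta-\beta'|\le|\theta-\theta'|\le\Theta\le\theta+\theta'\le\beta+\beta'.$$
Therefore
$$\beta_1:=\tfrac12(\beta+\beta'-\Theta)\in[0,\min\{\beta,\beta'\}].$$
Let $s_1=a\tan\beta_1$ and $W=(a,s_1)$. The angles at $O$ of the triangles $OWy_v$ and $OWy_{v'}$ add up to $\Theta$. We can therefore fill the angle $vxv'$ with congruent copies $xwv$ and $xwv'$ of these triangles, having the common side $[x,w]$; see Figure \ref{fig}. On each copy we let $\Pi$ be the isometry onto the original.

If $\beta_1\in\{0,\beta,\beta'\}$, the two copies fill the triangle $xvv'$. Otherwise each has the angle $\pi/2+\beta_1$ at $w$. Then $w$ is interior to $xvv'$, and there remains the triangle $Y=vwv'$, with the obtuse angle $\pi-2\beta_1$ at $w$. On $Y$ we put
$$\Pi(\xi)=(a,\zeta(\xi)),\qquad\zeta(\xi)=\max\{s-|\xi-v|,\ s'-|\xi-v'|\}.$$
By Lemma \ref{lens} of the Appendix, this map takes values in $MV$ and agrees with the two isometries on $[w,v]$ and $[w,v']$.

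\smallskip
In every case, if $v$ is a node, the segment $[x,v]$ is mapped isometrically onto $[O,y_v]$. When $d(v)=1$ this agrees with \eqref{outside}. So $\Pi$ is continuous in each cell, and by mirror symmetry it is continuous across the edges. It is $1$-Lipschitz on each piece of a locally finite subdivision into triangles, hence on $\R^2$. It is periodic, and $\Pi^{-1}(O)=X$. On a regular cell of side $1$ we are in case (c) with $\beta_1=0$, and each of the twelve triangles is mapped isometrically onto $T$. This proves the last assertion of the proposition.

\smallskip
\noindent\textbf{Step 3:} We estimate the contribution of each edge. Let $\Theta_e$ be the angle of $\Delta_e$ at $x$, and put
$$\E(e)=\int_{\Delta_e}K\circ\Pi+\Theta_eB(O).$$
Let $\E^*(e)$ be the same quantity for the triangle over the core, with $\E^*(e)=0$ if there is no core. Since $Q(V)=B(V)=0$, formula \eqref{outside} gives
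\be\label{core}
\E(e)=\E^*(e)+K(V)\,|\Delta_e\sm D_1(x)|\ge\E^*(e).
\ee

In case (c), Lemma \ref{lens} gives $\int_YK\circ\Pi\ge-2\beta_1A(W)$; this is trivially true when $Y$ is absent. Applying \eqref{sector} to the two other pieces, we find
\be\label{long}
\E^*(e)-2\E_0\ge2\int_0^{\beta_1}\big(G-A(W)\big)+\int_\beta^{\pi/6}G+\int_{\beta'}^{\pi/6}G\ \ge0.
\ee
Here we used that $G(\vp)\ge A(a,a\tan\vp)>A(W)$ for $\vp<\beta_1$. The middle expression in \eqref{long} is continuous in $(\beta_1,\beta,\beta')$ and vanishes only at $(0,\pi/6,\pi/6)$.

In cases (a) and (b), by construction,
\be\label{short}
\E^*(e)=\E(y_v,\theta_{v,e})\pm\E(y_{v'},\theta_{v',e}),
\ee
with the minus sign exactly in case (b). We group the terms of all the identities \eqref{short} by nodes. At a node which is not exceptional, every term has a plus sign and is at least $\E_0$, by Proposition \ref{triangles}(i). At an exceptional node $v$ of degree $k$, we use \eqref{angles}, \eqref{claim} and Proposition \ref{triangles}(ii),(iii). The $k$ terms add up to
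\be\label{exceptional}
\sum_{j=1}^{k-2}\E(y_v,\theta_{v,e_j})+\Big(\E(y_v,\theta_{v,e_{k-1}})-\E(y_v,\theta_{v,e_k})\Big)\ge(k-1)\E_0=k\E_0+|\E_0|.
\ee

Call an edge \textit{ordinary} if it has a core with no exceptional node. Such an edge satisfies $\E(e)\ge2\E_0$. Suppose that $\E(e)\to2\E_0$ along a sequence of ordinary edges, taken from arbitrary configurations. By \eqref{long}, or by \eqref{short} and Proposition \ref{triangles}(i), the triangle over the core tends to the equilateral triangle of side $1$. Since $K(V)>0$, \eqref{core} gives $|\Delta_e\sm D_1(x)|\to0$, so $\Delta_e$ has the same limit. Call an edge \textit{good} if it is ordinary and the three sides of $\Delta_e$ have lengths in $[1-\delta,1+\delta]$. We have shown that there is $\kappa_1=\kappa_1(p,q,r,\delta)>0$ such that $\E(e)\ge2\E_0+\kappa_1$ for every ordinary edge which is not good.

\smallskip
\noindent\textbf{Step 4:} We sum over the edges. Let $E$ be their number. Let $E_1$ be the number of edges without core, $E_2$ the number of ordinary edges which are not good, and $J$ the number of exceptional nodes. Step 3 gives
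$$\sum_e\E(e)\ge2E\,\E_0+|\E_0|(2E_1+J)+\kappa_1E_2.$$
By Euler's formula on the torus, $3n-E$ equals the sum $I\ge0$ of $\deg v-3$ over the Voronoi vertices. Moreover
$$2\sum_e\E(e)=\int_\T K\circ\Pi+2\pi nB(O),\qquad12\,\E_0=\int_HK+2\pi B(O).$$
It follows that
$$\int_\T K\circ\Pi-n\int_HK\ge2|\E_0|(2I+2E_1+J)+2\kappa_1E_2.$$
At most $3J+I$ edges end at exceptional nodes, so at most $E_1+E_2+3J+I$ edges are not good. We may assume that $\delta$ is small. Then a good edge has $\Theta_e$ close to $\pi/3$, so a cell with only good edges has six of them, and its point is $\delta$-regular. Hence $n_\delta(X)\le2(E_1+E_2+3J+I)$, and \eqref{main} follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{torus}.}
Let $u=U\circ\Pi$. This function is continuous, and it vanishes on $D_r(X)$ because $|\Pi|\le d$. It is locally Lipschitz outside $X$. Almost everywhere we have $|\nabla u|\le|\nabla U|\circ\Pi$ on $\{u>0\}$ and $\nabla u=0$ on $\{u=0\}$. Hence
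\be\label{pointwise}
F(u)-\frac1p|\nabla u|^p\ge L\circ\Pi\qquad\hbox{almost everywhere}.
\ee
Since $|\T|=n|H|$, we may replace $K$ by $L$ on both sides of \eqref{main}. As $\avint_HL=\mu(1/q-1/p)$, we obtain
\be\label{energy}
\avint_\T\Big(F(u)-\frac1p|\nabla u|^p\Big)\ge\mu\Big(\frac1q-\frac1p\Big)+\frac{\kappa\,n_\delta(X)}{n|H|}.
\ee
In particular $\nabla u\in L^p$, so $u\in W^{1,p}_0(\T\sm D_r(X))$. For $q=1$ the right-hand side is positive, so $\Pi(\T)\not\subset D$. Since $\Pi$ does not depend on $q$, we have $u\ne0$ for every $q$.

Let $s=(\avint_\T u^q)^{1/q}>0$ and $\la=\la_{p,q}(\T,X,r)$. The left-hand side of \eqref{energy} is at most $\mu s^q/q-\la s^p/p$. By \eqref{young},
\be\label{gap}
(\mu-\la)\frac{s^p}{p}\ge\frac{\kappa\,n_\delta(X)}{n|H|}.
\ee
Thus $\la\le\mu$. If $\la=\mu$, then $n_\delta(X)=0$ for every $\delta>0$. So all cells are regular hexagons of side $1$ centered at the points of $X$, and $X$ is congruent to $\Lambda$. Conversely, for such a set \eqref{bracket} gives $\la\ge\mu$.\qed

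%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{domain}: bounded domains}\label{sdomain}

We rescale and work in $\Om_n=\eps_n^{-1}\Om$, which has area $n|H|$, with discs of radius $r$. This multiplies $\la_{p,q}$ by $\eps_n^p$. Since $|\pa\Om|=0$, every neighborhood of $\pa\Om_n$ of fixed width has area $o(n)$. We denote by $\Sigma_n$ the one of width $10$.

\smallskip
\noindent\textbf{Step 1:} We show that lattices achieve the value $\mu$. Fix $\ell>1$, and let $X$ consist of the points of $\ell\Lambda$ whose cells meet $\Om_n$. These cells have total area $|\Om_n|+o(n)$, so $\#X\le n$ for large $n$. By \eqref{bracket} and scaling,
$$\la_{p,q}(\Om_n,X,r)\ge(1-o(1))\,\ell^{-p}\mu_{p,q}(r/\ell).$$
As $\ell\to1^+$, the normalized minimizers for $\mu_{p,q}(r/\ell)$ are bounded in $W^{1,p}(H)$, and their weak limits are admissible in \eqref{cell}. Hence $\liminf_{\ell\to1^+}\mu_{p,q}(r/\ell)\ge\mu$. Letting $\ell=\ell_n$ tend to $1$ slowly enough, we obtain portions of lattices with $\liminf\la_{p,q}\ge\mu$.

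\smallskip
\noindent\textbf{Step 2:} We bound $\la_n=\la_{p,q}(\Om_n,X_n,r)$ for arbitrary sets with $\#X_n\le n$. Let $X_n'$ be the set of points of $X_n$ at distance at most $1$ from $\Om_n$; the other points do not affect $\la_n$. Choose an integer $j=j(n)$ so large that $\Om_n\cup\Sigma_n$ lies inside a fundamental parallelogram of the torus $\T=\R^2/j\Lambda$. In $\T$ consider the set
$$\widetilde X=X_n'\cup(\Lambda\sm\Om_n),\qquad\#\widetilde X\le j^2-(n-\#X_n')+o(n),$$
and let $\Pi$ be its folding map. Put $\mathcal D_n=n_\delta(\widetilde X)+n-\#X_n'$. Since $\int_HK<0$ by \eqref{negative}, Proposition \ref{folding} gives, after decreasing $\kappa$,
$$\int_\T K\circ\Pi\ge j^2\int_HK+\kappa\mathcal D_n-o(n).$$
There are $j^2-n-o(n)$ cells of $\Lambda$ which do not meet $\Om_n\cup\Sigma_n$. They are also cells of $\widetilde X$, and each contributes exactly $\int_HK$. The rest of $\T\sm\Om_n$ has area $o(n)$, and $K$ is bounded above. Subtracting these contributions and adding $L_0|\Om_n|$, we get
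\be\label{local}
\int_{\Om_n}L\circ\Pi\ge n\int_HL+\kappa\mathcal D_n-o(n).
\ee

The function
$$u_n=\min\big\{U\circ\Pi,\ \|U\|_\infty\dist(\cdot,\R^2\sm\Om_n)\big\}$$
belongs to $W^{1,p}_0(\Om_n\sm D_r(X_n))$. By \eqref{pointwise}, and since $L$ is bounded above, we have $F(u_n)-|\nabla u_n|^p/p\ge L\circ\Pi-C\chi_{\Sigma_n}$ in $\Om_n$. Let $s_n=(\avint_{\Om_n}u_n^q)^{1/q}\le\|U\|_\infty$. As in \eqref{gap}, we deduce
\be\label{gap2}
(\mu-\la_n)\frac{s_n^p}{p}\ge\frac{\kappa\mathcal D_n}{n|H|}-o(1).
\ee
To see that $s_n$ stays away from zero, let $U_1$ be the function of Lemma \ref{monotone} for $q=1$. Inequality \eqref{local} for $q=1$ gives $\avint_{\Om_n}U_1\circ\Pi\ge1/p'-o(1)$. The continuous functions $U_1$ and $U$ have the same zeros in $T$, so $U_1\le1/(2p')+CU$. It follows that $\liminf s_n>0$. Therefore \eqref{gap2} yields $\limsup\la_n\le\mu$. Together with Step 1, this proves the first part of the theorem.

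\smallskip
\noindent\textbf{Step 3:} Suppose that $\la_n\to\mu$, and let $\delta$ be small. Then \eqref{gap2} gives $\mathcal D_n=o(n)$, so $n-o(n)$ points of $X_n'$ are $\delta$-regular in $\widetilde X$. Their cells have bounded diameter and area bounded below, so only $o(n)$ of these points lie in $\Sigma_n$. Within distance $10$ of each of the others, the sets $X_n$ and $\widetilde X$ coincide. These points are therefore $\delta$-regular in $X_n$ as well.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Further remarks and applications}\label{sfurther}

In the two corollaries below $p=2$ and $q=1$. For $c>0$, let $\vartheta(c)$ be the lower limit of $n$ times the infimum \eqref{problem} in the unit square. It is proved in \cite[Section 2]{BSV} that, for a load $0\le g\in L^2(\Om)$, the compliance multiplied by $n$ $\Gamma$-converges to
$$\int_\Om\frac{g^2}{\varrho}\,\vartheta^-(c\sqrt\varrho)\,dx.$$
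Here $\varrho$ is the density of the absolutely continuous part of the limit distribution of the centers, and $\vartheta^-$ is the lower semicontinuous envelope of $\vartheta$. We can now identify the integrand.

\begin{coro}
We have
$$\vartheta(c)=\frac{1}{|H|\,\mu_{2,1}(c\sqrt{|H|})}\quad\hbox{for }0<c<|H|^{-1/2},\qquad\vartheta(c)=0\quad\hbox{for }c\ge|H|^{-1/2}.$$
\end{coro}

\begin{proof}
The first formula is Theorem \ref{domain} combined with \eqref{compliance}. The second follows because $\vartheta$ is nonincreasing and, by compactness, $\mu_{2,1}(r)\to+\infty$ as $r\to1$.
\end{proof}

Letting $r\to0$ in Theorem \ref{torus}, we recover the periodic form of the Sandier--Serfaty conjecture. The statement is due to \cite{OA1}, see also \cite{OA2,MS}; what we add is a proof without computer assistance. Let $\mathcal G_\T$ be the solution with zero mean of $-\Delta\mathcal G_\T=\delta_0-|\T|^{-1}$, and let $R_\T=\lim_{x\to0}(\mathcal G_\T(x)+\frac1{2\pi}\ln|x|)$. We write $\T_0=\R^2/\Lambda$.

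\begin{coro}
If $|\T|=n|H|$ and $x_1,\dots,x_n\in\T$ are distinct, then
$$\sum_{i\ne j}\mathcal G_\T(x_i-x_j)+nR_\T\ge nR_{\T_0}.$$
\end{coro}

\begin{proof}
Let $X=\{x_1,\dots,x_n\}$, and let $w$ be the torsion function of $\T\sm D_r(X)$. The function $\psi=-|H|\sum_i\mathcal G_\T(\cdot-x_i)$ satisfies $-\Delta\psi=1$ outside $X$. So $\int|\nabla w|^2=\int w=\int\nabla w\cdot\nabla\psi$. The Cauchy--Schwarz inequality and an integration by parts give, as $r\to0$,
$$\int_\T w\le\int_{\T\sm D_r(X)}|\nabla\psi|^2=|H|^2\Big(\frac{n}{2\pi}\ln\frac1r+\sum_{i\ne j}\mathcal G_\T(x_i-x_j)+nR_\T\Big)+o(1).$$
Let $w_0$ be the torsion function of $\T_0\sm D$. Then $w_0+|H|\mathcal G_{\T_0}$ is harmonic in this set, and the maximum principle yields $\int_{\T_0}w_0=|H|^2(\frac1{2\pi}\ln\frac1r+R_{\T_0})+o(1)$. By Theorem \ref{torus}, $\int_\T w\ge n\int_{\T_0}w_0$. It remains to let $r\to0$.
\end{proof}

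\begin{rem}
Our argument bounds an energy from below by means of a test function, and it gives no sharp control of the maximum of the torsion function. It therefore does not decide whether honeycombs maximize the mean-to-max ratio for $2<p<+\infty$, as expected in \cite{BB}.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{}

This appendix contains the two elementary lemmas postponed from Sections \ref{scell} and \ref{storus}.

\begin{lemm}\label{numbers}
The inequalities \eqref{twonumbers} hold.
\end{lemm}

\begin{proof}
Let $s_0=a\tan\beta<1/2$ and $\vp=\arctan(s/a)$. By the definition of $G$ and Fubini's theorem,
$$\int_\beta^{\pi/6}G=\int_{s_0}^{1/2}m(s)\,g(s)\,ds,\qquad g(s)=\vp-\beta+\sin\vp\cos\vp.$$
Since $g'(s)=2a^{-1}\cos^4\vp$, the function $g$ is increasing and concave. Let $\langle\cdot\rangle$ be the average on $(s_0,\frac12)$ with the weight $\frac12-s$. By Lemma \ref{edge} and Chebyshev's integral inequality,
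$$\int_{s_0}^{1/2}mg\ge\langle g\rangle\int_{s_0}^{1/2}m=\langle g\rangle\,A(a,s_0).$$
The graph of $g$ lies above its chord, and $\sin2\beta\ge\beta$. Hence
$$\langle g\rangle\ge\frac23g(s_0)+\frac13g\Big(\frac12\Big)=\frac13\Big(\sin2\beta-\beta+\frac\pi6+\frac{\sqrt3}{4}\Big)\ge\frac13\Big(\frac\pi6+\frac{\sqrt3}{4}\Big)>0.31.$$
For the second inequality we substitute $u=\sin\tau$. Where the integrand is positive we have $\cos\tau\ge\sqrt{5/6}$. So the integral is at most
$$\sqrt{\frac65}\int_0^{1/\sqrt6}(1-6u^2)\,du=\frac{2}{3\sqrt5}<0.3.\qedhere$$
\end{proof}

\begin{lemm}\label{lens}
Let $Y=vwv'$ be a triangle with the obtuse angle $\pi-2\beta_1$ at $w$. Suppose that $|v-w|=s-s_1$ and $|v'-w|=s'-s_1$, where $s_1\ge0$ and $s,s'\le\frac12$. Let
$$\zeta(\xi)=\max\{s-|\xi-v|,\ s'-|\xi-v'|\}.$$
Then $s_1\le\zeta\le\frac12$ in $Y$, $\zeta(\xi)=s_1+|\xi-w|$ on $[w,v]\cup[w,v']$, and
$$\int_YK(a,\zeta(\xi))\,d\xi\ge-2\beta_1A(a,s_1).$$
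\end{lemm}

\begin{proof}
The altitude from $w$ cuts $Y$ into two right triangles with hypotenuses $[w,v]$ and $[w,v']$. This gives $\zeta\ge s_1$, and the upper bound is clear. On $[w,v]$ we have $s-|\xi-v|=s_1+|\xi-w|\ge s'-|\xi-v'|$ by the triangle inequality. The side $[w,v']$ is treated in the same way.

For $t>s_1$ let $\ell(t)$ be the length of $\{\zeta=t\}\cap Y$. Let $C_t$ and $C_t'$ be the discs of centers $v,v'$ and radii $(s-t)^+$, $(s'-t)^+$. Since the angle at $w$ is obtuse, $C_t$ does not meet $[w,v']$ and $C_t'$ does not meet $[w,v]$. So the two discs meet $Y$ in full circular sectors, whose angles $\alpha,\alpha'$ are the angles of $Y$ at $v,v'$. For the same reason, $Y$ contains exactly one half of the lens $C_t\cap C'_t$. Hence
$$\ell(t)=\alpha(s-t)^++\alpha'(s'-t)^+-\tfrac12\mathrm{Per}(C_t\cap C_t').$$
The lenses are convex and decrease with $t$, so their perimeters do not increase. As $\alpha+\alpha'=2\beta_1$, the function $\ell(t)+2\beta_1t$ is nondecreasing. We have $|\nabla\zeta|=1$ almost everywhere, $m\ge0$ and $m(\frac12)=0$. The coarea formula and an integration by parts therefore give
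$$\int_YK(a,\zeta)\,d\xi=-\int_{s_1}^{1/2}m'(t)\,\ell(t)\,dt\ge\int_{(s_1,1/2)}m\,d\ell\ge-2\beta_1\int_{s_1}^{1/2}m=-2\beta_1A(a,s_1).\qedhere$$
\end{proof}

\begin{thebibliography}{99}

\bib{BF}{L. Brasco, G. Franzina}{Convexity properties of Dirichlet integrals and Picone-type inequalities}{Kodai Math. J. {\bf 37} (2014), 769--799}

\bib{BB}{L. Briani, D. Bucur}{Mean-to-max ratio of the torsion function and honeycomb structures}{arXiv:2301.09319 (2023)}

\bib{BBV}{D. Bucur, G. Buttazzo, A. de Villeroch\'e}{Shape optimization with inradius constraint and emergence of honeycomb structures}{arXiv:2610.08072 (2026)}

\bib{BSV}{G. Buttazzo, F. Santambrogio, N. Varchon}{Asymptotics of an optimal compliance-location problem}{ESAIM Control Optim. Calc. Var. {\bf 12} (2006), 752--769}

\bib{DB}{E. DiBenedetto}{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}{Nonlinear Anal. {\bf 7} (1983), 827--850}

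\bib{Du}{V. N. Dubinin}{Symmetrization in the geometric theory of functions of a complex variable}{Russian Math. Surveys {\bf 49} (1994), 1--79}

\bib{FT}{L. Fejes T\'oth}{Lagerungen in der Ebene, auf der Kugel und im Raum}{Springer, Berlin, 1953}

\bib{GT}{D. Gilbarg, N. S. Trudinger}{Elliptic Partial Differential Equations of Second Order}{Second edition, Springer, Berlin, 1983}

\bib{KTW}{T. Kolokolnikov, M. S. Titcombe, M. J. Ward}{Optimizing the fundamental Neumann eigenvalue for the Laplacian in a domain with small traps}{European J. Appl. Math. {\bf 16} (2005), 161--200}

\bib{LU}{O. A. Ladyzhenskaya, N. N. Ural'tseva}{Linear and Quasilinear Elliptic Equations}{Academic Press, New York, 1968}

\bib{Li}{G. M. Lieberman}{Boundary regularity for solutions of degenerate elliptic equations}{Nonlinear Anal. {\bf 12} (1988), 1203--1219}

\bib{MB}{F. Morgan, R. Bolton}{Hexagonal economic regions solve the location problem}{Amer. Math. Monthly {\bf 109} (2002), 165--172}

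\bib{MS}{C. B. Muratov, T. M. Simon}{Rigidity of the Abrikosov lattice}{arXiv:2612.10083 (2026)}

\bib{Na}{A. Nayam}{Asymptotics of an optimal compliance-network problem}{Netw. Heterog. Media {\bf 8} (2013), 573--589}

\bib{OA1}{OpenAI}{Triangular minimality for planar Coulomb renormalized energy}{Preprint (2026), github.com/openai/math}

\bib{OA2}{OpenAI}{Universal optimality of the triangular lattice}{Preprint (2026), github.com/openai/math}

\bib{SS}{E. Sandier, S. Serfaty}{From the Ginzburg--Landau model to vortex lattice problems}{Comm. Math. Phys. {\bf 313} (2012), 635--743}

\bib{To}{P. Tolksdorf}{Regularity for a more general class of quasilinear elliptic equations}{J. Differential Equations {\bf 51} (1984), 126--150}

\end{thebibliography}

\end{document}
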